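\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem*{maintheo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}

\title[DPP and complete K\"ahler--Einstein metrics]{Determinantal point processes and complete K\"ahler--Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every complex manifold a sequence of biholomorphically invariant point processes. They are determinantal conditionally on a Poisson process on the canonical bundle, and no weight or metric enters their definition. We prove that if the manifold carries a complete K\"ahler--Einstein metric of negative Ricci curvature, then the empirical measures converge exponentially fast to its volume form. Nothing is assumed about sectional curvature, injectivity radius or volume. In particular, this gives a probabilistic construction of the Cheng--Yau--Mok metric on every bounded pseudoconvex domain. The result is a noncompact counterpart of Berman's construction of K\"ahler--Einstein metrics on varieties of general type.
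\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Hilbert space of holomorphic sections defines a determinantal point process, and the distribution of its points reflects the curvature of the weight. For compact manifolds, Berman \cite{B14}, building on work with Boucksom \cite{BB}, proved a large deviation principle whose minimizer is the Monge--Amp\`ere measure of the equilibrium weight. Eum \cite{Eum} recently obtained such a principle for processes with infinitely many points on Stein manifolds. In these results the weight is given, and the points recover its geometry.

A central aim of the subject is to go in the other direction: to let the points produce a canonical metric from the complex structure alone. Berman achieved this for compact manifolds of general type \cite{B17,B18}. His process has density proportional to $|\det(s_i(x_j))|^{2/k}$, where $(s_i)$ is a basis of $H^0(X,kK_X)$, and its empirical measure converges to the K\"ahler--Einstein volume form. An extension to log canonical pairs is announced in \cite{B18}. This construction needs a finite dimensional space of sections and a limit measure of finite mass. Neither is available for the complete K\"ahler--Einstein metrics of Cheng--Yau \cite{CY80} and Mok--Yau \cite{MY} on bounded pseudoconvex domains. Deterministic approximations of these metrics by iterated Bergman kernels go back to Tsuji \cite{Ts}, and converge uniformly under bounded geometry assumptions \cite{Yoo,DT}. We know of no canonical probabilistic construction of them.

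In this paper we give one, valid for all complete K\"ahler--Einstein metrics of negative Ricci curvature. Let $X$ be a connected complex manifold of dimension $n\ge1$, and let $K_X^\times$ be its canonical bundle minus the zero section. In a chart, write a point of $K_X^\times$ over $x$ as $\eta=w\,dZ$, where $dZ=dz^1\wedge\dots\wedge dz^n$, and put $t=|w|^2$. With $d\lambda$ denoting Lebesgue measure,
\[
d\Lambda=\pi^{-1}d\lambda(w)\,d\lambda(x)
\]
does not depend on the chart. So $K_X^\times$ carries a canonical Poisson process $\Pi_k$ of intensity $k^n\Lambda$, for each integer $k\geq2$. A pluricanonical form $s=f\,dZ^{\otimes k}$ defines a function
\[
\hat s(\eta)=f(x)/w^k
\]
on $K_X^\times$. If $\int_X|f|^{2/k}d\lambda<\infty$, then almost surely $\hat s\in\ell^2(\Pi_k)$. Let $\Xi_k\subset\Pi_k$ be the determinantal process of the closed subspace generated by these functions, and let $\Theta_k$ be its projection to $X$. Let $B_k$ be the diagonal Bergman kernel of this subspace and put $\phi_k=k^{-1}\log B_k$. See Definition \ref{def} for details.

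We write $\MA(\psi)=(\frac{i}{2\pi}\partial\bar\partial\psi)^n/n!$. If $\operatorname{Ric}\omega=-\omega$, we define $\mu$ and $\phi$ by
\[
\mu=\frac{\omega^n}{(2\pi)^nn!}=e^\phi d\lambda,
\]
so that $\omega=\ddb\phi$ and $\MA(\phi)=\mu$. The disc bundle $\mathbb D=\{t\le e^{\phi(x)}\}\subset K_X^\times$ is well defined, and $\Lambda|_{\mathbb D}$ projects to $\mu$. The main theorem says that $\Xi_k$ selects essentially the Poisson points lying in $\mathbb D$.

\begin{maintheo}[=Theorem \ref{main}]
Suppose that $X$ carries a complete K\"ahler metric with $\operatorname{Ric}\omega=-\omega$. Let $K\subset X$ be compact, let $h$ be a bounded Borel function on $K_X^\times$ vanishing outside the fibers over $K$, let $\mathcal O$ be an $L^1_{\rm loc}$ neighborhood of $\phi$, and let $\eps>0$. There is $c>0$ such that, for all large $k$, with probability at least $1-e^{-ck^n}$:
\begin{enumerate}[label=\textup{(\roman*)}]
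\item $\Xi_k$ and $\Pi_k\cap\mathbb D$ differ by at most $\eps k^n$ points over $K$;
\item $\bigl|k^{-n}\sum_{\eta\in\Xi_k}h(\eta)-\int_{\mathbb D}h\,d\Lambda\bigr|\le\eps$;
\item $\phi_k\in\mathcal O$.
\end{enumerate}
Consequently $k^{-n}\Theta_k\to\mu$ vaguely and $\ddb\phi_k\to\omega$ weakly, almost surely. Moreover, $\E\Theta_k=k^ne^{\psi_k}d\lambda$ with $\psi_k$ plurisubharmonic, and $\psi_k\to\phi$ in $L^1_{\rm loc}$.
\end{maintheo}

The speed $k^n$ is optimal in (ii), since $\Pi_k\cap\mathbb D$ has no point over $K$ with probability $e^{-k^n\mu(K)}$. Besides bounded pseudoconvex domains, the theorem covers hyperbolic Riemann surfaces, the quasi-projective manifolds of \cite{Ko}, complete K\"ahler manifolds with negatively pinched holomorphic sectional curvature \cite{WY}, and all their coverings. The same conclusions hold for the singular K\"ahler--Einstein metric of a projective manifold of general type (Theorem \ref{general}).

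\begin{example}
Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain, with no regularity assumed of its boundary. Take a Poisson process $\{(x_j,t_j)\}$ of constant intensity on $\Omega\times(0,\infty)$. Then $\Theta_k$ is the Bergman determinantal process of the random atomic measure $\sum_jt_j^{-k}\delta_{x_j}$, formed with the holomorphic functions in $L^{2/k}(\Omega)$. Although the environment is homogeneous, $k^{-n}\Theta_k$ converges to $e^\phi d\lambda$, where $\phi$ is the complete solution of $\det(\phi_{j\bar l})=\pi^ne^\phi$. For the unit ball the limit is $\pi^{-n}(n+1)^n(1-|z|^2)^{-n-1}d\lambda$.
\end{example}

The upper bound on $\phi_k$ comes from a local argument. A determinant of $N$ holomorphic functions vanishes to order about $N^{1+1/n}$ when its arguments collide, and this forces limits of $\phi_k$ to be subsolutions of the K\"ahler--Einstein equation. The lower bound is global. It requires sections that are small at infinitely many random points, in regions where we have no control of the geometry. We obtain them from subsolutions of \emph{finite volume} that approximate $\phi$. These exist on every complete K\"ahler--Einstein manifold of negative Ricci curvature (Theorem \ref{finite}).

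Section 2 contains the analytic and probabilistic tools. In Section 3 we define the processes, construct the subsolutions, analyze the random Bergman kernels and prove the main theorem. Section 4 describes what remains open.

\section{Preliminaries}

\subsection{Preliminaries on complex geometry}

In a chart we identify a section of $kK_X$ with its coefficient. A \emph{weight} is a collection of local functions $\psi$ such that $e^\psi d\lambda$ is a globally defined measure. For a connected open set $Y\subset X$, let $\mathcal P(Y)$ be the set of plurisubharmonic (psh) weights on $Y$, including $\psi\equiv-\infty$. We give it the topology of $L^1_{\rm loc}$ convergence of $e^\psi$. By \cite[Theorems 3.2.12, 3.2.13]{Ho}:
\begin{itemize}
\item away from $-\infty$, this is the topology of $L^1_{\rm loc}$ convergence of $\psi$;
\item families that are locally uniformly bounded above are relatively compact;
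\item if $g$ is a continuous weight and $K$ is compact, the condition ``$\psi<g$ on $K$'' is open (Hartogs' lemma).
\end{itemize}

For a psh weight $\psi$, let $H_k(\psi)$ be the space of $s\in H^0(X,kK_X)$ with
\[
\|s\|_\psi^2=\int_X|s|^2e^{-(k-1)\psi}d\lambda<\infty .
\]
Put $B_{k,\psi}(x)=\sup_{\|s\|_\psi\le1}|s(x)|^2$ and $\beta_{k,\psi}=B_{k,\psi}e^{-(k-1)\psi}d\lambda$. We recall the standard peak section asymptotics; see \cite{Ti,B09} and \cite[Section 3.3]{Eum}.

\begin{proposition}\label{bergman}
Let $\omega$ be a complete K\"ahler metric and let $\ddb\psi\ge a\omega$ with $a>0$. If $\psi$ is smooth on an open set $U$, then the density of $k^{-n}\beta_{k,\psi}$ converges to that of $\MA(\psi)$ locally uniformly on $U$.
\end{proposition}

\begin{proof}
Near $x\in U$ write $\psi=2\operatorname{Re}P+Q+O(|z-x|^3)$, with $P$ a holomorphic polynomial and $Q$ the Levi form. The submean inequality on balls of radius $R/\sqrt k$, followed by $R\to\infty$, gives the upper bound. For the lower bound, cut off $e^{(k-1)P}dZ^{\otimes k}$ in a small fixed ball. Its $\bar\partial$ has exponentially small norm. By Demailly's estimate for singular weights on complete K\"ahler manifolds \cite[Theorem 5.1]{De}, a correction of exponentially small norm makes it holomorphic. The correction is holomorphic near $x$, so its weighted value at $x$ is exponentially small too. All constants are locally uniform in $x$.
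\end{proof}

We also need an Agmon-type form of H\"ormander's estimate, of the kind used for off-diagonal Bergman kernel bounds \cite{Del}. Let $d$ be the distance from a fixed point.

\begin{lemma}\label{agmon}
Let $\omega$ be a complete K\"ahler metric, and let $L$ be a line bundle with a smooth Hermitian metric of curvature at least $a\omega$, $a>0$. For every smooth compactly supported $\bar\partial$-closed $L$-valued $(n,1)$-form $g$, there is a solution of $\bar\partial v=g$ with
\[
\|v\|^2\le\|g\|^2/a,\qquad \|e^{\gamma d/2}v\|^2\le16\|e^{\gamma d/2}g\|^2/a.
\]
Here $\gamma=c_0\sqrt a$, and $c_0>0$ depends only on $n$.
\end{lemma}

\begin{proof}
By completeness and the Bochner--Kodaira inequality,
\[
\mathfrak q(\alpha):=\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2\ge a\|\alpha\|^2
\]
on $(n,1)$-forms. Put $\alpha=\Box^{-1}g$ and $v=\bar\partial^*\alpha$. Then $\bar\partial v=g$, and the first bound holds. Let $u=e^{\gamma\min(d,T)/2}$. The Leibniz rule gives
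\[
\mathfrak q(u\alpha)\le\operatorname{Re}\langle g,u^2\alpha\rangle+C_n\gamma^2\|u\alpha\|^2 .
\]
If $C_n\gamma^2\le a/2$, then $\mathfrak q(u\alpha)\le2\|ug\|\|u\alpha\|$, whence $\mathfrak q(u\alpha)\le4\|ug\|^2/a$. Also $\|uv\|\le2\,\mathfrak q(u\alpha)^{1/2}$. Let $T\to\infty$.
\end{proof}

\subsection{Preliminaries on probability}

A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if, for some $c>0$, the complements have probability at most $e^{-ck^n}$ for large $k$. A point $\psi\in\mathcal P(Y)$ is \emph{negligible} for a sequence of random weights if it has a neighborhood that the sequence avoids w.o.p. A compact set of negligible points is then avoided w.o.p.

For Poisson processes we use the Laplace functional and the Mecke formula \cite{LP}. They imply the following Chernoff bounds. If the intensity is $k^n\nu$ with $\nu$ finite, and $h$ is bounded, then $|\sum h-k^n\int h\,d\nu|\le\eps k^n$ w.o.p. For any intensity,
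\begin{equation}\label{chernoff}
0\le Y_k\le1,\quad \E\textstyle\sum Y_k\le Ak^n\quad\Longrightarrow\quad \sum Y_k\le(A+\eps)k^n\ \text{ w.o.p.}
\end{equation}
The bound \eqref{chernoff} also holds for sums of independent Bernoulli variables.

A closed subspace of $\ell^2$ of a countable set defines a determinantal process, whose kernel is the orthogonal projection. The number of its points in a set of finite trace is distributed as a sum of independent Bernoulli variables \cite[Section 4.5]{HKPV}.

\begin{theorem}[$\eps$-net theorem, see \cite{BEHW}]\label{net}
Consider a measurable family of sets of Vapnik--Chervonenkis (VC) dimension at most $D$, and $J\ge\max(D,8/\eps)$ independent points with a common law. The probability that some set of the family of measure at least $\eps$ contains none of the points is at most $2(2eJ/D)^D2^{-\eps J/2}$.
\end{theorem}

The next lemma is used for both the upper and the lower bound. Let $x\mapsto v_x$ be a measurable family of vectors in a Hilbert space, and let $\tau\ge0$. Given points $x_1,\dots,x_m$, let $\Gamma$ be the Gram matrix of the $v_{x_j}$, with principal submatrices $\Gamma_S$. Put
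\[
b_j(x)=\min_{c\in\mathbb C^j}\Bigl(\bigl\|v_x-\sum_{i\le j}c_iv_{x_i}\bigr\|^2+\tau|c|^2\Bigr).
\]
These functions decrease with $j$. Gram--Schmidt applied to the vectors $v_{x_j}\oplus\sqrt\tau e_j$ gives
\begin{equation}\label{gs}
\det(\tau I+\Gamma_S)\ge\prod_{j\in S}\bigl(\tau+b_{j-1}(x_j)\bigr).
\end{equation}
If $\tau>0$, the Cauchy--Schwarz inequality gives, for every $f\ne0$,
\begin{equation}\label{dual}
b_m(x)\ge\frac{|\langle f,v_x\rangle|^2}{\|f\|^2+\tau^{-1}\sum_i|\langle f,v_{x_i}\rangle|^2}.
\end{equation}

\begin{lemma}\label{greedy}
Let $x_1,\dots,x_m$ be a Poisson process of intensity $k^n\nu$, with $\nu$ finite, listed in random order. The vectors, $\tau$ and a threshold $\kappa>0$ may depend on $k$. Let $S=\{j:b_{j-1}(x_j)\ge\kappa\}$. For $0\le h\le1$ and $\theta>0$, w.o.p.
\[
\sum_{j\in S}h(x_j)\ge k^n\Bigl(\int_{\{b_m\ge\kappa\}}h\,d\nu-\theta\Bigr).
\]
\end{lemma}

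\begin{proof}
Condition on $m$. Given the earlier points, $h(x_j)\mathbf 1_{j\in S}$ has mean $|\nu|^{-1}\int_{\{b_{j-1}\ge\kappa\}}h\,d\nu$, and $b_{j-1}\ge b_m$. Apply Azuma's inequality and the Chernoff bound for $m$.
\end{proof}

\section{Main results}

\subsection{Definition of the canonical processes}

In this subsection $X$ is any connected complex manifold. Let
\[
\mathcal A_k=\Bigl\{s\in H^0(X,kK_X):\int_X|s|^{2/k}d\lambda<\infty\Bigr\}.
\]
The integral is the pseudonorm of Narasimhan and Simha \cite{NS}, and it makes $\mathcal A_k$ a separable metric vector space. In the variables $(x,t)$ the measure $\Lambda$ becomes $d\lambda(x)\,dt$. Hence, as for the LePage series of a stable law,
\begin{equation}\label{stable}
\E\exp\bigl(-u\|\hat s\|^2_{\ell^2(\Pi_k)}\bigr)=\exp\Bigl(-k^n\,\Gamma(1-\tfrac1k)\,u^{1/k}\int_X|s|^{2/k}d\lambda\Bigr),\quad u>0.
\end{equation}
So $\hat s\in\ell^2(\Pi_k)$ almost surely for each $s\in\mathcal A_k$. Choose increasing finite dimensional subspaces $V_j\subset\mathcal A_k$ with dense union $V$.

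\begin{definition}\label{def}
Let $\mathcal H_k$ be the closure of $\{\hat s:s\in V\}$ in $\ell^2(\Pi_k)$. Conditionally on $\Pi_k$, let $\Xi_k$ be the determinantal process of $\mathcal H_k$. Let $\Theta_k$ be its projection to $X$, viewed as a counting measure. Put
\[
B_k(x)=\sup\{|s(x)|^2:s\in V,\ \|\hat s\|_{\ell^2(\Pi_k)}\le1\},\qquad\phi_k=\tfrac1k\log B_k .
\]
\end{definition}

Determinantal subsampling of random point clouds also occurs in statistics; see \cite{JK}. Here the conditional probability that $\eta\in\Pi_k$ belongs to $\Xi_k$ is
\begin{equation}\label{rho}
\rho_k(\eta)=\bigl(e^{\phi_k(x)}/t\bigr)^k\le1 .
\end{equation}
By \eqref{stable}, convergence in $\mathcal A_k$ implies convergence in probability in $\ell^2(\Pi_k)$. Thus
\begin{equation}\label{contains}
\text{for each }s\in\mathcal A_k,\text{ almost surely }\hat s\in\mathcal H_k .
\end{equation}
So $\mathcal H_k$ is almost surely independent of the choice of $V_j$, and the laws of $\Xi_k$ and $\Theta_k$ are biholomorphic invariants.

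We write $\mathbb B_r$ for the Euclidean ball of radius $r$ about $0$.

\begin{lemma}\label{apriori}
There is $A_0=A_0(n)$ such that, in any chart containing $\overline{\mathbb B}_3$,
\[
\mathbb P\Bigl(\sup_{\mathbb B_1}\phi_k>A\Bigr)\le\exp(-k^ne^{A/3}),\qquad A\ge A_0,\ k\ge2 .
\]
\end{lemma}

\begin{proof}
On this event there is a holomorphic $f$ with $|f(x)|^2\le t^k$ at all Poisson points, such that $g=k^{-1}\log|f|^2$ exceeds $A$ at a point of $\mathbb B_1$. We use the usual doubling argument (cf.\ \cite{PQS}). Starting at that point, move from $y$ to any point of $B(y,2g(y)^{-2})$ where $g>g(y)+1$, for as long as possible. The total distance travelled is less than $1$, and $g$ is bounded above on $\mathbb B_2$, so we stop at some $y$. Put $T=g(y)>A$, $r=T^{-2}$ and $F=f/f(y)$.

Then $|F|\le e^{k/2}$ on $B(y,2r)$. By the submean inequality for $\log|F|$, we have $|F|\ge e^{-k/2}$ on at least half of $B(y,r)$. At Poisson points with $t\le e^{T/2}$ we have $|F|\le e^{-kT/4}$. By Cauchy's estimates, the Taylor polynomial of $F$ at $y$ of degree $5k$ is within $e^{-k/2}/10$ of $F$ on $B(y,r)$. Multiply it by $2e^{k/2}$ and by a suitable power of $i$, and call the result $P$. The set
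\[
B(y,r)\cap\{\operatorname{Re}P>1\}
\]
has volume at least $|\mathbb B_r|/8\geq cj^{-4n}$, where $j=\lfloor T\rfloor$. No Poisson point with $t\le e^{j/2}$ lies over it.

Such sets are intersections of a ball with a half-space in a space of functions of dimension $O(k^n)$. Their VC dimension is therefore at most $D=\lceil Ck^n\rceil$. Let $J=\lfloor k^ne^{j/2}|\mathbb B_3|/2\rfloor$. Except with probability $e^{-cJ}$, at least $J$ Poisson points with $t\le e^{j/2}$ lie over $\mathbb B_3$. Their base points are independent and uniform. By Theorem \ref{net}, a given $j$ occurs with probability at most
\[
e^{-cJ}+\exp\bigl(k^n(Cj-cj^{-4n}e^{j/2})\bigr).
\]
Sum over $j\ge\lfloor A\rfloor$.
\end{proof}

So $B_k$ is almost surely locally bounded. By Gram--Schmidt it is a sum of squared moduli of holomorphic sections. Hence it is continuous and $\phi_k\in\mathcal P(X)$. By \eqref{rho} it is determined by $\mathcal H_k$, because $\Pi_k$ has dense projection to $X$. Also by \eqref{rho}, $\Theta_k$ is locally finite. Applying the lemma on a countable cover, with increasing values of $A$, we find that
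\begin{equation}\label{tight}
\text{there is a compact set }\mathcal C\subset\mathcal P(X)\text{ such that }\phi_k\in\mathcal C\text{ w.o.p.}
\end{equation}

\subsection{Pluripotential theory on complete K\"ahler--Einstein manifolds}

In this subsection $\omega$ is complete and $\operatorname{Ric}\omega=-\omega$. By Bishop's inequality there is $b>0$ with $\int e^{-bd}d\mu<\infty$.

\begin{theorem}\label{finite}
Let $K\subset X$ be compact and $\delta>0$. There are a psh weight $\psi$, smooth outside a proper analytic subset $Z$, and a compact set $L\subset X\setminus Z$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\ddb\psi\ge a\omega$ for some $a>0$;
\item $\psi=\phi-3\delta$ on $K$;
\item $\MA(\psi)\ge e^{\delta}e^{\psi}d\lambda$ on $L$;
\item $\int_{X\setminus L}e^\psi d\lambda\le\delta$.
\end{enumerate}
\end{theorem}

The proof rests on an approximation theorem in the spirit of Bers' theorem in one variable \cite{Be}. Fix an integer $p\ge2$. For a section $s$ of $pK_X$, consider the function $N(s)=|s|^{2/p}e^{-\phi}$. It is subadditive in $s$, and $\|s\|_\phi^2=\int N(s)^pd\mu$. We lower the exponent from $p$ to below $1$. The use of the section itself as a weight is borrowed from Berndtsson and P\u aun \cite{BP}.

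\begin{lemma}\label{approx}
There is $a=a(p)\in(0,1/2)$ with the following property. For $s\in H_p(\phi)$, $K$ compact and $\eps>0$, there is $s'\in H^0(X,pK_X)$ with
\[
\int N(s')^{1-a}d\mu<\infty,\quad \sup_KN(s'-s)<\eps,\quad\int\bigl(N(s'-s)-\eps\bigr)_+d\mu<\eps .
\]
\end{lemma}

\begin{proof}
\emph{(1) One step.} Let $1<q\le p$ and $\gamma=c_0\sqrt{q-1}$. Let $0<q'<q$ satisfy
\begin{equation}\label{step}
\gamma qq'\ge bp(q-q').
\end{equation}
Let $s\neq0$ be holomorphic with $\int N(s)^qd\mu<\infty$. We claim that there is a holomorphic $s'$ with $\int N(s')^{q'}d\mu<\infty$ and $\int N(s'-s)^qd\mu$ arbitrarily small.

Equip $(p-1)K_X$ with the smooth weight
\[
(q-1)\phi+(1-q/p)\log(|s|^2+\sigma e^{p\phi}),\qquad0<\sigma<1 .
\]
Its curvature is at least $(q-1)\omega$. The corresponding squared norm of a section $v$ of $pK_X$ is $\int N(v)^p(N(s)^p+\sigma)^{q/p-1}d\mu$. Let $\chi\in C_c^\infty(X)$, $0\le\chi\le1$, and solve $\bar\partial v_\sigma=\bar\partial(\chi s)$ by Lemma \ref{agmon}. The holomorphic sections $\chi s-v_\sigma$ are bounded in $L^2_{\rm loc}$, so a subsequence converges to some $s'$ as $\sigma\to0$. By Fatou's lemma, $v=\chi s-s'$ and $G=N(v)^pN(s)^{q-p}$ satisfy
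\[
\int G\,d\mu\le\frac{C\sup|d\chi|^2}{q-1}\int N(s)^qd\mu,\qquad\int Ge^{\gamma d}d\mu<\infty .
\]
By H\"older's inequality,
\[
\int N(v)^qd\mu\le\Bigl(\int G\,d\mu\Bigr)^{q/p}\Bigl(\int N(s)^qd\mu\Bigr)^{1-q/p}.
\]
By completeness, we can take $\chi=1$ on any given compact set with $\sup|d\chi|$ arbitrarily small. This makes $\int N(s'-s)^qd\mu$ arbitrarily small. Next,
\[
N(v)^{q'}=(Ge^{\gamma d})^{\frac{q'}p}\,\bigl(N(s)^q\bigr)^{\frac{q'}q-\frac{q'}p}\,\Bigl(e^{-\frac{\gamma qq'}{p(q-q')}d}\Bigr)^{1-\frac{q'}q}.
\]
The three outer exponents are nonnegative and sum to $1$. The three bases are integrable, the last one by \eqref{step}. H\"older's inequality proves the claim.

\emph{(2) Iteration.} For small $a>0$, the pair $q=1+a$, $q'=1-a$ satisfies \eqref{step}: the left side is of order $\sqrt a$, and the right side is of order $a$. On $[1+a,p]$ the inequality \eqref{step} holds for all steps below a fixed size. So finitely many steps lead from the exponent $p$ to $1-a$. Each step changes the section by some $r$ with $\int N(r)^qd\mu$ arbitrarily small, where $q>1$. Now use the submean inequality on $K$, the bound $(y-\eps)_+\le\eps^{1-q}y^q$, and the subadditivity of $N$.
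\end{proof}

\begin{lemma}\label{cutoff}
For $K$ compact and $\eps>0$ there is a quasi-psh function $v$, smooth outside a proper analytic subset, such that $v=0$ on $K$, $\omega+\ddb v\ge a\omega$ for some $a\in(0,1)$, and
\[
\int e^vd\mu<\infty,\qquad\int(e^v-1)_+d\mu<\eps .
\]
\end{lemma}

\begin{proof}
Fix a compact neighborhood $K'$ of $K$, and a smooth function $0\le\chi\le1$ equal to $1$ on $K$ and supported in the interior of $K'$. Let $\sigma>0$ be small.

By Proposition \ref{bergman}, for large $p$ every point of $K'$ admits a unit vector $s\in H_p(\phi)$ with $N(s)^p\ge4$ at that point. For all unit vectors, $N(s)^{p/2}$ and its Lipschitz constant on $K'$ are bounded by a fixed power of $p$, by Cauchy's estimates on balls of radius $1/p$. Choosing a net of points, we obtain unit vectors $s_1,\dots,s_M$, with $M\le p^C$, such that
\[
F=\Bigl(\sum_iN(s_i)^p\Bigr)^{1/p}
\]
satisfies $1\le F\le e^\sigma$ on $K'$. Moreover $\int(F-e^\sigma)_+d\mu\le Me^{-\sigma(p-1)}<\sigma/2$ for large $p$. Fix such a $p$.

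Replace each $s_i$ by an approximation $s_i'$ from Lemma \ref{approx}, and define $F'$ accordingly. Since $|F'-F|\le\sum_iN(s_i'-s_i)$, we can arrange that $v_0=(1-a)\log F'$ satisfies
\[
|v_0|\le2\sigma\text{ on }K',\qquad\int e^{v_0}d\mu<\infty,\qquad\int(e^{v_0}-e^{2\sigma})_+d\mu<\sigma .
\]
Also $\omega+\ddb v_0\ge a\omega$, and $v_0$ is smooth off the common zeros of the $s_i'$.

For small $\sigma$, the function $u=8\sigma(\chi-1)$ satisfies $\omega+\ddb u\ge\omega/2$. On $K'$ let $v$ be a regularized maximum of $v_0-4\sigma$ and $u$ that exceeds the maximum by at most $\sigma$ and equals it where the arguments differ by at least $\sigma$. Outside $K'$ put $v=v_0-4\sigma$. The two definitions agree where $\chi=0$, and $v=u=0$ on $K$. Finally,
\[
\int(e^v-1)_+d\mu\le(e^\sigma-1)\mu(K')+\sigma,
\]
which is less than $\eps$ for small $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
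Fix $\alpha\in(0,1)$ with $(1-\alpha)^n\ge e^{-\delta}$, and let $\eps>0$ be small. Let $v_1,a_1$ be given by Lemma \ref{cutoff} for $K$ and $\eps$. Define $T$ by $e^{-\alpha T}=(\alpha a_1)^n$. The set $\{v_1>-T\}$ has finite $\mu$-measure. So there is a compact $K_2\supset K$ with $\mu(\{v_1>-T\}\setminus K_2^\circ)<\eps$. Let $v_2$ be given by the lemma for $K_2$ and $\eps$. Put
\[
v=\alpha v_1+(1-\alpha)v_2,\qquad\psi=\phi+v-3\delta,
\]
and let $Z$ be the union of the two singular sets. Then (a) and (b) hold, and $\int e^vd\mu<\infty$. Let
\[
E=\{v_1>\delta\}\cup\{v_2>\delta\}\cup\bigl(\{v_1>-T\}\setminus K_2^\circ\bigr)\cup Z .
\]
Then $\mu(E)\le2\eps/\delta+\eps$, and $\int_Ee^vd\mu\le\mu(E)+2\eps<\delta$ for small $\eps$.

On $K_2^\circ\setminus E$ we have $v\le\delta$ and $\MA(\psi)\ge(1-\alpha)^n\mu\ge e^{v-2\delta}\mu$. Outside $K_2^\circ\cup E$ we have $v\le\delta-\alpha T$ and $\MA(\psi)\ge(\alpha a_1)^n\mu\ge e^{v-\delta}\mu$. So the inequality in (c) holds off $E$. Take for $L$ a large compact subset of $X\setminus E$.
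\end{proof}

We next give the form of the Schwarz lemma that we need. Let $\psi\in\mathcal P(X)$. Take a chart containing $\overline{\mathbb B}_{Rr}$, where $R>1$, and a level $\ell\in\mathbb R$. Put $q=\max(\psi,\ell)$. Let $A_q(r)$ be the mean of $q$ on $\mathbb B_r$, and let $\theta$ be the proportion of $\mathbb B_r$ on which $\psi>\ell$. We call $\psi$ \emph{admissible} if, for all such data,
\begin{equation}\label{adm}
A_q(Rr)-A_q(r)\ge\frac{2\pi n}{n+1}\,e^{\ell/n}\,\theta^{1+1/n}\,r^2\log R .
\end{equation}
This definition makes sense on any complex manifold.

\begin{lemma}\label{schwarz}
Every admissible weight satisfies $\psi\le\phi$.
\end{lemma}

\begin{proof}
Suppose that a smooth function $g$ touches $\psi$ from above at the center of a chart, and let $\ell<g(0)$. Then $q\le g$ near $0$, with equality at $0$. The mean of $g-\psi\ge0$ on $\mathbb B_r$ is $O(r^2)$, so $\theta\to1$ as $r\to0$. Summing \eqref{adm} over the radii $rR^{-j}$, $j\ge1$, gives
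\[
A_g(r)-g(0)\ge\frac{2\pi n}{n+1}\,\frac{\log R}{R^2-1}\,e^{\ell/n}r^2(1-o(1)).
\]
The left side is $\frac{r^2}{n+1}\sum_jg_{j\bar j}(0)+o(r^2)$. Letting $r\to0$, $R\to1$ and $\ell\to g(0)$, we get $\sum_jg_{j\bar j}(0)\ge n\pi e^{g(0)/n}$.

Choose the chart so that $\phi_{j\bar l}(0)=\delta_{jl}$. Then $e^{\phi(0)}=\pi^{-n}$. With $\Delta=\operatorname{tr}_\omega\ddb$, we have shown that
\begin{equation}\label{visc}
\Delta v\ge n(e^{v/n}-1)
\end{equation}
at any point where a smooth function $v$ touches $\psi-\phi$ from above.

We conclude with the barrier of Cheng and Yau \cite{CY75}. Suppose that $(\psi-\phi)(x_0)>\eps>0$, and let $d$ be the distance from $x_0$. On the relatively compact ball $\{d<T\}$, $T\ge1$, put $y=1-d^2/T^2$ and $v=\eps-2n\log y$. The function $\psi-\phi-v$ attains a positive maximum. By Laplacian comparison and Calabi's support functions for the distance, $v$ has at the maximum point a smooth upper support function with Laplacian at most $C_n/(Ty^2)$. By \eqref{visc} this Laplacian is at least $n(e^{\eps/n}y^{-2}-1)\ge\eps y^{-2}$. This is impossible for large $T$.
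\end{proof}

\subsection{Random Bergman kernel asymptotics}

We begin with the local result behind the upper bound.

\begin{proposition}\label{pauli}
On any connected complex manifold, a weight $\psi\in\mathcal P(X)$ that is not admissible is negligible for $(\phi_k)$.
\end{proposition}

\begin{proof}
Fix data violating \eqref{adm}, and put $E=\mathbb B_r\cap\{\psi>\ell\}$. Since $A_q$ is nondecreasing, $|E|>0$. Fix $\delta>0$ so small that $u=e^{\ell-\delta}$ satisfies
\begin{equation}\label{violate}
A_q(Rr)-A_q(r)<\frac{2\pi n}{n+1}u^{1/n}\theta^{1+1/n}r^2\log R .
\end{equation}
Let $\eps>0$. We write $o_\eps$ for quantities whose absolute value, for $k\ge k(\eps)$, is bounded by a function of $\eps$ that tends to $0$ with $\eps$.

Fix a ball $U\supset\overline{\mathbb B}_{Rr}$, relatively compact in the chart. Convolving $q$, we get a smooth $g$ near $\overline U$ with $q\le g\le M$ and $\int_U(g-q)\le\eps^2$, where $M$ is independent of $\eps$. There is a neighborhood $\mathcal O$ of $\psi$ whose elements are less than $g+\eps$ on $\overline U$, and greater than $g-\eps$ on $E$ outside a set of volume $2\eps$.

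Let $x_1,\dots,x_m$ be the base points of the Poisson points over $E$ with $t\le u$. They form a Poisson process of intensity $k^nu\mathbf 1_Ed\lambda$, so w.o.p.\ $m=k^n(u|E|+o_\eps)$. We show that $\phi_k\in\mathcal O$ is incompatible with finitely many events of overwhelming probability.

\emph{(1) A large determinant.} Let $G(z,z')$ be the Bergman kernel of $L^2(U,e^{-kg}d\lambda)$. By the submean inequality, for large $k$,
\begin{equation}\label{Gbound}
G(z,z)\le e^{k(g(z)+\eps)}\quad\text{on }\overline{\mathbb B}_{Rr}.
\end{equation}
Put $v_x=e^{-k(g(x)+\eps)/2}G(\cdot,x)$, so that $\|v_x\|\le1$, and put $\tau=e^{-\delta k}$.

Suppose $\phi_k\in\mathcal O$, and let $x\in E$ satisfy $\phi_k(x)>g(x)-\eps$. There is $s\in V$ with $\|\hat s\|\le1$ and $|\langle s,v_x\rangle|^2\ge e^{-2\eps k}$. Since $|s|^2\le e^{k\phi_k}$, its squared norm on $U$ is at most $|U|e^{\eps k}$. Since $|s(x_i)|^2\le u^k$ and $g\ge\ell$, we have $|\langle s,v_{x_i}\rangle|^2\le\tau$. By \eqref{dual}, $b_m(x)\ge e^{-4\eps k}$.

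By Lemma \ref{greedy}, all but $o_\eps k^n$ indices therefore satisfy $b_{j-1}(x_j)\ge e^{-4\eps k}$. The remaining factors in \eqref{gs} are at least $\tau$. Hence
\[
\sum_S\tau^{m-|S|}\det\Gamma_S=\det(\tau I+\Gamma)\ge e^{-o_\eps k^{n+1}} .
\]
There are $2^m$ terms, and $\det\Gamma_S\le1$. So some $S$ satisfies
\begin{equation}\label{large}
m-|S|=o_\eps k^n,\qquad\det\Gamma_S\ge e^{-o_\eps k^{n+1}} .
\end{equation}

\emph{(2) Vanishing at a collision.} Consider the holomorphic function
\[
F(\zeta)=\det\bigl[G(\zeta x_i,x_j)\bigr]_{i,j\in S},\qquad|\zeta|\le R .
\]
Expand $G(\cdot,x_j)$ in monomials and apply the Cauchy--Binet formula. The order of vanishing of $F$ at $0$ is at least the least total degree $D$ of $|S|$ distinct monomials. Since $|\mathbb B_r|=\pi^nr^{2n}/n!$,
\[
D=\frac{n+o(1)}{n+1}|S|\,(n!|S|)^{1/n}
=k^{n+1}\Bigl(u|\mathbb B_r|\frac{\pi n}{n+1}u^{1/n}\theta^{1+1/n}r^2+o_\eps\Bigr).
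\]
The Schwarz lemma gives $F(1)^2\le R^{-2D}\max_{|\zeta|=R}|F(\zeta)|^2$. The Cauchy--Schwarz inequality in the exterior power and Hadamard's inequality give $|F(\zeta)|^2\le F(1)\prod_{i\in S}G(\zeta x_i,\zeta x_i)$. With \eqref{Gbound}, we obtain
\begin{equation}\label{small}
\log\det\Gamma_S\le-2D\log R+k\max_{|\zeta|=R}\sum_{i\in S}\bigl(g(\zeta x_i)-g(x_i)\bigr).
\end{equation}

As $\ell\le g\le M$, summing over all $i$ changes the sum by $o_\eps k^n$. Apply the Chernoff bound to a finite net of values of $\zeta$. W.o.p., uniformly in $\zeta$, the sum equals
\[
k^n\Bigl(u\int_E\bigl(q(\zeta x)-q(x)\bigr)d\lambda+o_\eps\Bigr).
\]
On $\mathbb B_r\setminus E$ the integrand is nonnegative, because $q(x)=\ell$ there. So the integral is at most $|\mathbb B_r|(A_q(Rr)-A_q(r))$. By \eqref{violate}, the right side of \eqref{small} is at most $-(c+o_\eps)k^{n+1}$, with $c>0$ independent of $\eps$. For small $\eps$ this contradicts \eqref{large}.
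\end{proof}

For the rest of this subsection, fix $\psi,Z,L,\delta$ as in Theorem \ref{finite}. Put $Y=X\setminus Z$ and $\nu=\mathbf 1_Le^\psi d\lambda$. Let $v_x\in H_k(\psi)$ now denote the normalized reproducing kernel, so that
\[
|\langle s,v_x\rangle|^2=|s(x)|^2/B_{k,\psi}(x),
\]
with $v_x=0$ where $B_{k,\psi}$ vanishes. Let $T_h$ be the Toeplitz operator on $H_k(\psi)$ with symbol $h$. For points $x_i$, let $Q_S$ be the projection onto the span of the $v_{x_i}$, $i\in S$.

The next lemma says that this span is located near the points whenever their Gram determinant is not too small. We vary the weight, as in the equidistribution theorem for Fekete points \cite{BBW}, and use Fredholm determinants as in \cite[Section 3.4]{Eum}.

\begin{lemma}\label{locate}
Let $h\in C_c^\infty(Y)$ be real and let $A>0$. There is $C$ such that the following holds for small $\eps>0$ and $k\ge k(\eps)$. If $x_i\in L$, $|S|\le Ak^n$ and $\det\Gamma_S\ge e^{-\eps k|S|}$, then
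\[
\Tr(Q_ST_h)\ge\sum_{i\in S}h(x_i)-C\sqrt\eps\,k^n .
\]
\end{lemma}

\begin{proof}
Write $k'=k-1$. For small $|\sigma|$, Proposition \ref{bergman} applies to $\psi+\sigma h$. Let $M_\sigma$ be the Toeplitz operator with symbol $e^{-k'\sigma h}$, so that $\langle M_\sigma s,s\rangle=\|s\|^2_{\psi+\sigma h}$. It is positive and invertible, and $M_\sigma-I$ is trace class. By the operator Jensen inequality,
\[
R_\sigma:=\log M_\sigma+k'\sigma T_h\ge0 .
\]
The operator $M_\sigma^{-1}\partial_\sigma M_\sigma$ is the Toeplitz operator of $-k'h$ on $H_k(\psi+\sigma h)$, whose trace is $-k'\int h\,\beta_{k,\psi+\sigma h}$. Hence
\[
\Tr R_\sigma=k'\int_0^\sigma\!\!\int h\,(\beta_{k,\psi}-\beta_{k,\psi+\sigma'h})\,d\sigma'\le(C\sigma^2+o(1))k^{n+1}.
\]
Here we used Proposition \ref{bergman} and dominated convergence; the Bergman densities are uniformly $O(k^n)$ on the support of $h$ by the submean inequality.

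On $L$ we have $\langle M_\sigma^{-1}v_x,v_x\rangle=B_{k,\psi+\sigma h}(x)/B_{k,\psi}(x)\le Ce^{k'\sigma h(x)}$. Hadamard's inequality for the matrix $[\langle M_\sigma^{-1}v_{x_i},v_{x_j}\rangle]$ gives
\[
\det\Gamma_S\cdot\det\bigl(Q_SM_\sigma^{-1}|_{\operatorname{Ran}Q_S}\bigr)\le C^{|S|}\exp\Bigl(k'\sigma\sum_{i\in S}h(x_i)\Bigr).
\]
By Jensen's inequality, the logarithm of the second determinant is at least
\[
-\Tr(Q_S\log M_\sigma)\ge k'\sigma\Tr(Q_ST_h)-\Tr R_\sigma .
\]
Thus $\sigma\bigl(\Tr(Q_ST_h)-\sum_Sh(x_i)\bigr)\le(A\eps+C\sigma^2+o(1))k^n$. Take $\sigma=-\sqrt\eps$.
\end{proof}

\begin{theorem}\label{rank}
Let $x_1,\dots,x_m$ be a Poisson process of intensity $k^n\nu$, and let $\eps>0$. W.o.p.\ there is a subspace $W\subset H_k(\psi)$ with $m-\eps k^n\le\dim W\le m$ such that
\begin{equation}\label{W}
\sum_i|s(x_i)|^2e^{-k\psi(x_i)}>e^{-\eps k}\|s\|_\psi^2,\qquad0\ne s\in W .
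\end{equation}
\end{theorem}

\begin{proof}
Take $\tau=0$ in the definition of $b_j$. Then $b_mB_{k,\psi}$ is the Bergman kernel of the sections vanishing at all the $x_i$. So
\[
\chi_k=k^{-1}\log(b_mB_{k,\psi})
\]
belongs to $\mathcal P(Y)$. By Proposition \ref{bergman}, $k^{-1}\log B_{k,\psi}\to\psi$ locally uniformly on $Y$. As $b_m\le1$, the $\chi_k$ lie in a fixed compact set, and every $\chi\not\le\psi$ is negligible for them.

We claim that every $\chi\le\psi$ with $\chi\ne\psi$ is negligible too. The set $U=\{\chi<\psi\}\subset Y$ is open and nonempty. By (a) and (c) of Theorem \ref{finite}, $\MA(\psi)(U)>\nu(U)$. Choose $\theta>0$ and a compact $U'\subset U$ with
\[
\MA(\psi)(U')\ge\nu(U)+5\theta.
\]
Choose $h\in C_c^\infty(Y\setminus U')$ with $0\le h\le1$ and $h=1$ on $L\setminus U$. Put $A=\nu(L)+1$, and choose $\eps_1$ so small that $C\sqrt{\eps_1}<\theta$ in Lemma \ref{locate}.

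For $\chi_k$ in a suitable neighborhood of $\chi$ and large $k$, we have $b_m\le e^{-ck}$ on $U'$, by Hartogs' lemma. We also have $b_m\ge e^{-\eps_1k}$ on $L\setminus U$ outside a set of $\nu$-measure $\theta$. Let $S$ be the set of Lemma \ref{greedy} with $\kappa=e^{-\eps_1k}$. Off an event of probability at most $e^{-ck^n}$, that lemma, \eqref{gs} and Lemma \ref{locate} give
\[
\Tr(Q_ST_h)\ge k^n\bigl(\nu(L\setminus U)-3\theta\bigr).
\]
The projection $Q\ge Q_S$ onto the span of all the $v_{x_i}$ has Bergman measure $(1-b_m)\beta_{k,\psi}$. Since $h+\mathbf 1_{U'}\le1$,
\[
m\ge\Tr Q\ge\Tr(Q_ST_h)+\int_{U'}(1-b_m)\beta_{k,\psi}\ge k^n\bigl(\nu(L)+\theta\bigr).
\]
W.o.p.\ this inequality fails, which proves the claim.

Hence $\chi_k$ lies in any given neighborhood of $\psi$ w.o.p. Fix $\eps_2>0$, and apply Lemma \ref{greedy} with $h=1$ and $\kappa=e^{-\eps_2k}$. W.o.p.\ we get a set $S$ with $|S|\ge m-\eps k^n/2$ and $\det\Gamma_S\ge e^{-\eps_2km}$. The eigenvalues of $\Gamma_S$ are at most $m$. So at most $\eps_2m/\eps+o(k^n)$ of them are at most $e^{-\eps k}$, and this number is below $\eps k^n/2$ for small $\eps_2$.

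Let $W$ be spanned by the eigenvectors of $\sum_{i\in S}\langle\cdot,v_{x_i}\rangle v_{x_i}$ with eigenvalue greater than $e^{-\eps k}$. Since $B_{k,\psi}\ge e^{k\psi}$ on $L$ for large $k$, \eqref{W} follows.
\end{proof}

\subsection{Proof of the convergence theorem}

\begin{theorem}\label{main}
If $X$ carries a complete K\"ahler metric with $\operatorname{Ric}\omega=-\omega$, then the events \textup{(i)--(iii)} of the Introduction hold w.o.p. Moreover $\E\Theta_k=k^ne^{\psi_k}d\lambda$, where $\psi_k\in\mathcal P(X)$ and $\psi_k\to\phi$.
\end{theorem}

\begin{proof}
\emph{(1) Few points outside $\mathbb D$ are selected.} Let $\eps>0$. By Hartogs' lemma, the set $\{\psi\in\mathcal C:\sup_K(\psi-\phi)\ge\eps\}$ is compact. Its elements are negligible, by Lemma \ref{schwarz} and Proposition \ref{pauli}. By \eqref{tight}, w.o.p.\ $\phi_k<\phi+\eps$ on $K$. On this event, \eqref{rho} gives $\rho_k\le\min\{1,(e^{\phi+\eps}/t)^k\}$ over $K$. The sum of this bound over the points of $\Pi_k\setminus\mathbb D$ above $K$ has mean
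\[
k^n\Bigl(\frac{k}{k-1}e^\eps-1\Bigr)\mu(K).
\]
By \eqref{chernoff}, for every $\theta>0$, w.o.p.
\begin{equation}\label{outside}
\sum_{\eta\in\Pi_k\setminus\mathbb D,\ x\in K}\rho_k(\eta)\le\theta k^n .
\end{equation}

\emph{(2) Most points inside $\mathbb D$ are selected.} Let $\delta>0$, and take $\psi,L$ from Theorem \ref{finite}. By H\"older's inequality,
\[
\int|s|^{2/k}d\lambda\le\|s\|_\psi^{2/k}\Bigl(\int e^\psi d\lambda\Bigr)^{1-1/k},
\]
so $H_k(\psi)\subset\mathcal A_k$. Choose $0<\eps<\delta$ with $(e^{3\eps}-1)\int e^\psi d\lambda\le\delta$. Split $\Pi_k$ into three independent parts:
\begin{itemize}
\item \emph{inner} points, with $x\in L$ and $t\le e^{\psi(x)}$;
\item \emph{outer} points, with $t>e^{\psi(x)+3\eps}$;
\item \emph{middle} points, which are all the others.
\end{itemize}
The middle region has $\Lambda$-measure at most $2\delta$. So w.o.p.\ there are at most $3\delta k^n$ middle points.

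Apply Theorem \ref{rank} to the base points of the $m$ inner points; w.o.p.\ $m=O(k^n)$. As \eqref{W} is an open condition, we can choose $W$, measurably in the inner points, to be spanned by elements of a fixed countable dense subset of $H_k(\psi)$. By \eqref{contains}, almost surely $\hat s\in\mathcal H_k$ for all $s\in W$.

Condition on the inner points. Let $(s_j)$ be an orthonormal basis of $W$, and put $F=e^{2\eps k}\sum_j|\hat s_j|^2$. Integrating $t^{-k}$ over $t>e^{\psi+3\eps}$ gives
\[
\E\sum_{\rm outer}F(\eta)=\frac{k^n\dim W}{k-1}\,e^{2\eps k-3\eps(k-1)}\longrightarrow0 .
\]
By \eqref{chernoff}, w.o.p.\ $\sum_{\rm outer}\min(1,F)\le\delta k^n$. Then at most $\delta k^n$ outer points have $F\ge1$, and the sum of $F$ over the other outer points is at most $\delta k^n$.

Let $W'\subset W$ consist of the sections vanishing at the middle points and at the outer points with $F\ge1$. Then $\dim W'\ge m-5\delta k^n$. For $0\ne s\in W'$,
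\[
\sum_{\rm inner}|\hat s|^2>e^{-\eps k}\|s\|_\psi^2,\qquad\sum_{\rm not\ inner}|\hat s|^2\le\delta k^ne^{-2\eps k}\|s\|_\psi^2 .
\]
So $\mathcal H_k$ has a subspace of dimension $\dim W'$ whose unit vectors have mass $1-o(1)$ on the inner points. Therefore $\sum_{\rm inner}(1-\rho_k)\le6\delta k^n$.

Over $K$, the part of $\mathbb D$ that is not inner has $\Lambda$-measure at most $3\delta\mu(K)+\delta$, by (b) and (d) of Theorem \ref{finite}. Since $\delta$ is arbitrary, for every $\theta>0$, w.o.p.
\begin{equation}\label{inside}
\sum_{\eta\in\Pi_k\cap\mathbb D,\ x\in K}\bigl(1-\rho_k(\eta)\bigr)\le\theta k^n .
\end{equation}

\emph{(3) Conclusion.} Given $\Pi_k$, consider the number of selected points outside $\mathbb D$ and the number of unselected points inside $\mathbb D$, both over $K$. Each is distributed as a sum of independent Bernoulli variables. Their means are the left sides of \eqref{outside} and \eqref{inside}. This proves (i). Statement (ii) follows from (i) and the Chernoff bound for $\Pi_k\cap\mathbb D$.

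For (iii), by \eqref{tight} it suffices to show that every $\chi\ne\phi$ is negligible. We know this unless $\chi\le\phi$. In that case there are a closed ball $K$ and $a>0$ such that all weights near $\chi$ are less than $\phi-2a$ on $K$. W.o.p., at least $ck^n$ Poisson points over $K$ satisfy $e^{\phi-a}\le t\le e^\phi$. If $\phi_k$ is near $\chi$, all of them have $\rho_k\le e^{-ak}$, which contradicts \eqref{inside}. This proves (iii). Almost sure convergence, under any coupling of the processes, follows from the Borel--Cantelli lemma.

Finally, let $B_{k,j}$ be the Bergman kernel of $V_j$ for the norm of $\ell^2(\Pi_k)$. If a point $\eta$ is added to $\Pi_k$, its inclusion probability in the process of $V_j$ is $B_{k,j}(x)/(B_{k,j}(x)+t^k)$. The Mecke formula and monotone convergence in $j$ give
\[
\E\Theta_k=k^n\,\E\int_0^\infty\frac{B_k\,dt}{B_k+t^k}\,d\lambda=k^n\frac{\pi/k}{\sin(\pi/k)}\,\E e^{\phi_k}d\lambda .
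\]
By Lemma \ref{apriori}, the local suprema of $e^{\phi_k}$ are uniformly integrable. So $\log\E e^{\phi_k}$ is psh, and by (iii), $\E e^{\phi_k}\to e^\phi$ in $L^1_{\rm loc}$.
\end{proof}

The same process also yields the singular metrics treated in \cite{B18}. Let $X$ be projective of general type, and put $v=\lim k^{-n}h^0(X,kK_X)$. By \cite{BEGZ}, the non-pluripolar measure $\MA(\psi)$ of a psh weight has mass at most $v$. Moreover, there is a unique psh weight $\phi$ such that $\MA(\phi)=e^\phi d\lambda$ has mass $v$.

\begin{theorem}\label{general}
For $X$ projective of general type and this weight $\phi$, the conclusions of Theorem \ref{main} hold.
\end{theorem}

\begin{proof}
Suppose that $\psi$ is not negligible, and let $g>\psi$ be a continuous weight. If $\phi_k<g$, then
\[
h^0(X,kK_X)=\sum\rho_k\le\sum\min\{1,(e^g/t)^k\}.
\]
By \eqref{chernoff} this forces $v\le\int e^gd\lambda$. Hence $v\le\int e^\psi d\lambda$.

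By Proposition \ref{pauli}, $\psi$ is admissible. Divide \eqref{adm} by $r^2$, regard both sides as functions of the center, and let $r\to0$ and $R\to1$. We get
\[
\sum_jq_{j\bar j}\ge n\pi e^{\ell/n}\mathbf 1_{\{\psi>\ell\}}
\]
as distributions, in every chart. Apply this after all linear coordinate changes of determinant $1$. The convolutions $q*\varrho$ then satisfy
\[
\det\bigl((q*\varrho)_{j\bar l}\bigr)^{1/n}\ge\pi e^{\ell/n}\,\mathbf 1_{\{\psi>\ell\}}*\varrho .
\]
By continuity of $\MA$ along decreasing sequences \cite{BT}, $\MA(q)\ge e^\ell\mathbf 1_{\{\psi>\ell\}}d\lambda$. As $\ell$ is arbitrary, $\MA(\psi)\ge e^\psi d\lambda$. Comparing masses gives $\psi=\phi$. With \eqref{tight}, this proves (iii).

For any continuous $g>\phi$ we now have $\phi_k<g$ w.o.p. Taking $\int(e^g-e^\phi)d\lambda$ small gives \eqref{outside} with $K=X$. Since $\sum\rho_k=k^n(v+o(1))$ and $\Lambda(\mathbb D)=v$, we also get \eqref{inside}. The remaining assertions follow as before.
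\end{proof}

\section{Outlook}

We have proved exponential concentration at speed $k^n$, but not a full large deviation principle. The proof suggests a rate function for $\phi_k$, namely the cost of giving a Poisson process of intensity $e^\psi d\lambda$ the density $\MA(\psi)$:
\[
\int_X\bigl(F\log F-F+1\bigr)e^\psi d\lambda,\qquad F=\frac{\MA(\psi)}{e^\psi d\lambda}.
\]
On a noncompact manifold this must be supplemented by a condition at infinity, since it also vanishes on incomplete K\"ahler--Einstein metrics.

Our process differs from Berman's even when $X$ is compact, and we do not know whether his has a canonical infinite volume limit. Finally, $\Theta_k$ exists on every complex manifold, and Lemma \ref{apriori} and Proposition \ref{pauli} hold in that generality. It would be interesting to identify its limit on manifolds that carry no complete K\"ahler--Einstein metric.

\begin{thebibliography}{BEHW}

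\bibitem[BT]{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem[B09]{B09} R. J. Berman, \emph{Bergman kernels and equilibrium measures for line bundles over projective manifolds}, Amer. J. Math. 131 (2009).

\bibitem[B14]{B14} R. J. Berman, \emph{Determinantal point processes and fermions on complex manifolds: large deviations and bosonization}, Comm. Math. Phys. 327 (2014).

\bibitem[B17]{B17} R. J. Berman, \emph{Large deviations for Gibbs measures with singular Hamiltonians and emergence of K\"ahler--Einstein metrics}, Comm. Math. Phys. 354 (2017).

\bibitem[B18]{B18} R. J. Berman, \emph{K\"ahler--Einstein metrics, canonical random point processes and birational geometry}, Proc. Sympos. Pure Math. 97.1 (2018); arXiv:1307.3634.

\bibitem[BB]{BB} R. J. Berman and S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010).

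\bibitem[BBW]{BBW} R. J. Berman, S. Boucksom and D. Witt Nystr\"om, \emph{Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Math. 207 (2011).

\bibitem[BP]{BP} B. Berndtsson and M. P\u aun, \emph{Bergman kernels and subadjunction}, arXiv:1002.4145.

\bibitem[Be]{Be} L. Bers, \emph{An approximation theorem}, J. Analyse Math. 14 (1965).

\bibitem[BEHW]{BEHW} A. Blumer, A. Ehrenfeucht, D. Haussler and M. K. Warmuth, \emph{Learnability and the Vapnik--Chervonenkis dimension}, J. ACM 36 (1989).

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[CY75]{CY75} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem[CY80]{CY80} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on non-compact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. 33 (1980).

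\bibitem[DT]{DT} Q.-T. Dang and T. D. T\^o, \emph{An iterative construction of complete K\"ahler--Einstein metrics}, arXiv:2410.12599.

\bibitem[Del]{Del} H. Delin, \emph{Pointwise estimates for the weighted Bergman projection kernel in $\mathbb C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation}, Ann. Inst. Fourier 48 (1998).

\bibitem[Dem]{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

\bibitem[Eum]{Eum} K. Eum, \emph{Large deviation principle for determinantal point processes on Stein manifolds}, arXiv:2610.17669.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{Notions of Convexity}, Birkh\"auser, 1994.

\bibitem[HKPV]{HKPV} J. B. Hough, M. Krishnapur, Y. Peres and B. Vir\'ag, \emph{Zeros of Gaussian Analytic Functions and Determinantal Point Processes}, Amer. Math. Soc., 2009.

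\bibitem[JK]{JK} H. Jaquard and N. Keriven, \emph{Statistical consistency of discrete-to-continuous limits of determinantal point processes}, arXiv:2603.01670.

\bibitem[Ko]{Ko} R. Kobayashi, \emph{K\"ahler--Einstein metric on an open algebraic manifold}, Osaka J. Math. 21 (1984).

\bibitem[LP]{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge Univ. Press, 2017.

\bibitem[MY]{MY} N. Mok and S.-T. Yau, \emph{Completeness of the K\"ahler--Einstein metric on bounded domains and the characterization of domains of holomorphy by curvature conditions}, Proc. Sympos. Pure Math. 39 (1983).

\bibitem[NS]{NS} M. S. Narasimhan and R. R. Simha, \emph{Manifolds with ample canonical class}, Invent. Math. 5 (1968).

\bibitem[PQS]{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems, I}, Duke Math. J. 139 (2007).

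\bibitem[Ti]{Ti} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).

\bibitem[Ts]{Ts} H. Tsuji, \emph{Dynamical construction of K\"ahler--Einstein metrics on bounded pseudoconvex domains}, arXiv:1311.4038.

\bibitem[WY]{WY} D. Wu and S.-T. Yau, \emph{Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Yoo]{Yoo} S. Yoo, \emph{Invariant weighted Bergman metrics on domains}, arXiv:2406.19588.

\end{thebibliography}

\end{document}
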